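# The Boltzmann gas on the line does not scatter: complete cooling and a diagonal limit equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of finite-mass solutions of the Boltzmann equation with one space variable and three velocity variables. The data may be arbitrarily large, and the kernel may be hard spheres, a cutoff hard potential or cutoff Maxwell molecules. Energy is conserved and the velocity distribution converges, but no nonzero solution scatters to free transport. Instead, the thermal energy is entirely converted into bulk motion. For hard spheres we show that the cooling is logarithmic in time, and in the dilute limit we derive an effective equation in which only particles with the same longitudinal velocity collide. We use the concentration mechanism found by Cristian and Velázquez for coagulation with sedimentation, together with a new monotonicity formula.

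## 1. Introduction

### 1.1 The problem

Write $v=(u,w)\in\mathbb R\times\mathbb R^2$. A slab of gas expanding into vacuum obeys

$$\partial_tf+u\,\partial_xf=\varepsilon Q(f,f),\qquad x\in\mathbb R,\quad t\ge1,\quad f(1)=f_0. \tag{1}$$

The parameter $\varepsilon\in(0,1]$ can be absorbed into the size of the data. It matters only in the dilute limit.

Put $z=v-v_*=(z_1,z_\perp)$ and $V=(v+v_*)/2=(V_1,V_\perp)$. The post-collisional velocities are $v',v_*'=V\pm|z|\sigma/2$. The collision operator is $Q(f,g)=Q^+(f,g)-f\nu_g$, where

$$\nu_g=\int|z|^\gamma g_*\,dv_*,\qquad \int Q^+(f,g)\Phi\,dv=\int |z|^\gamma\, b\Big(\frac z{|z|}\cdot\sigma\Big)\Phi(v')\,fg_*\,d\sigma\,dv_*\,dv .$$

Here $d\sigma$ is the uniform probability measure on $S^2$, $0\le\gamma\le1$, $b\ge0$ and $\int b\,d\sigma=1$. Hard spheres correspond to $\gamma=1$, $b=1$. We always assume

$$f_0\ge0,\qquad m:=\int f_0>0,\qquad \int(1+x^2+|v|^2+|\log f_0|)f_0<\infty .$$

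Let $\rho(t,x)$ be the density and $U(t,x)$ the mean velocity. The thermal energy is

$$\Theta(t)=\int|v-U(t,x)|^2f\,dx\,dv .$$

What happens as $t\to\infty$? If collisions became negligible, $f$ would scatter to a free solution $S_th(x,v)=h(x-tu,v)$ and the transverse temperature would freeze. If the Euler equations remained valid, one would expect $\Theta\sim t^{-2/3}$. The problem is critical, because dispersion reduces the collision rate only like $1/t$.

### 1.2 Previous results

* In $\mathbb R^d_x\times\mathbb R^d_v$ with $d\ge2$, small localized solutions are global and scatter. See Illner and Shinbrot [10], and Bardos, Gamba, Golse and Levermore [1], who also prove scattering for every solution bounded by a global Maxwellian. Equation (1) has no global Maxwellian of finite positive mass.
* For discrete-velocity models on the line, global existence and convergence to free waves go back to Tartar [14], Beale [2] and Bony [4].
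* For the planar equation, Cercignani [5, 6] used Bony's functional to estimate collision integrals. He obtained energy-conserving weak solutions for Maxwell molecules.
* Biryuk, Craig and Panferov [3] and Wynter [15] obtained large strong solutions for bounded kernels that vanish at small relative speed and decay at large relative speed. For those kernels, Wynter proved $\|\rho(t)\|_\infty\to0$ on the line.
* Zhu [16] recently proved large-data global well-posedness for hard spheres, on the circle or on the line with a Maxwellian background. The bounds grow exponentially in time and give no asymptotics.
* Homoenergetic expansions, which are special solutions of infinite mass, are studied in [11].

To my knowledge, the asymptotic behaviour of finite-mass solutions of (1) was open for all the kernels above, even for small data.

### 1.3 Solutions

A solution is *mild* if the gain and loss terms are locally integrable, and (1) holds, along almost every characteristic. It is *strong* if, in addition, these terms lie in $L^1_{\rm loc}([1,\infty);L^1(\Omega\,dx\,dv))$, where $\Omega=1+x^2+|v|^2$.

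For general data we use the standard approximation. Multiply the kernel by

$$\kappa_j=(1+\rho/j)^{-1}\min(1,j/|z|)^\gamma .$$

The resulting operator is Lipschitz on $L^1$ and has collision frequency at most $j^2$. So the truncated equation has a unique strong solution $f_j$ with datum $f_0$. The DiPerna–Lions theorem [8], whose proof is the same in planar symmetry, gives the following along a subsequence:

* $f_j(t)\rightharpoonup f(t)$ weakly in $L^1$, for every $t$;
* $\int f_j\psi\,dv\to\int f\psi\,dv$ in $L^1_{\rm loc}(dt\,dx)$, for every $\psi\in L^\infty(\mathbb R^3)$;
* $f\in C([1,\infty);L^1)$ is a renormalized, hence mild, solution.

Below, **solution** means a strong solution or any such limit. In particular, solutions exist for all data. A solution is *even* if it is invariant under $w\mapsto-w$. If $f_0$ is even, so are the $f_j$ and their limits.

### 1.4 New results

**Theorem 1 (large data).** Let $0\le\gamma\le1$ and let $f$ be a solution.

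**(a)** Mass, momentum and energy are conserved, and
$$\int_1^\infty\!\!\int|v-v_*|^{2+\gamma}ff_*\,dv\,dv_*\,dx\,dt<\infty .$$

**(b)** There is a measure $\mu_\infty$ on $\mathbb R^3$ such that, for every continuous $\Psi$ of at most quadratic growth,
$$\int\Psi(x/t,v)f(t)\,dx\,dv\longrightarrow\int\Psi(u,v)\,\mu_\infty(dv).$$

**(c)** There is a set $\mathcal N$ with $\int_{\mathcal N}dt/t<\infty$ such that $\Theta(t)\to0$ as $t\to\infty$ outside $\mathcal N$.

**(d)** The solution does not scatter. For every $h\in L^1$,
$$\|f(t)-S_th\|_{L^1}\to m+\|h\|_{L^1}\qquad(t\to\infty,\ t\notin\mathcal N).$$

**(e)** If $\int wf\,dv\equiv0$, for example if $f$ is even, then $\Theta(t)\to0$ with no exceptional set. In this case $\mu_\infty$ is carried by the axis $\{w=0\}$, and it has all the initial energy.

**Theorem 2 (logarithmic cooling).** Consider hard spheres. For each $\bar m$ there is $k_0\in(2,3)$ such that the following holds for $2<k\le k_0$ and all even solutions of mass at most $\bar m$.

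**(a)** If $\int(|x|^k+|v|^k)f_0<\infty$, then, with $C$ independent of $\varepsilon$,
$$\sup_t\int|v|^kf\le C,\qquad \Theta(t)\le C(1+\varepsilon\log t)^{-(1-2/k)} .$$

**(b)** The exponent is attained. If $f_0$ is comparable to $\mathbf 1_{|x|\le1}\langle v\rangle^{-k-3}$, then
$$\Theta(t)=(\log t)^{-(1-2/k)+o(1)} .$$

**(c)** If $f_0$ has a positive lower bound near some point $(x_0,u_0,0)$, then $\Theta(t)\ge t^{-o(1)}$ and $\limsup_{t\to\infty}(\log t)^4\Theta(t)>0$.

Thus both the free-molecular and the Euler predictions fail, already for an initially Maxwellian slab.

For a function $G(u,w)$, let $G|_a$ be the measure $\delta_a(du)\otimes G(a,w)\,dw$. For hard spheres define

$$q_G(a,v)=Q^+(G|_a,G|_a)(v),\qquad \nu^{\rm d}_G(u,w)=\int|w-w_*|\,G(u,w_*)\,dw_* .$$

Formula (13) below shows that $q_G$ is a function. The *diagonal Boltzmann equation* is

$$\partial_\tau G=\int_{\mathbb R} q_G(a,\cdot)\,da-\nu^{\rm d}_G\,G,\qquad G(0)=\int f_0\,dx . \tag{2}$$

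Its collision rate is $|v-v_*|\,\delta(u-u_*)$. Let $L^1_i$ denote $L^1$ with weight $\langle v\rangle^i$, and put $[G]_i=\operatorname{ess\,sup}_u\int\langle v\rangle^i|G|\,dw$.

**Theorem 3 (dilute limit).** Consider hard spheres, and let $f_0\le C\langle x\rangle^{-4}\langle v\rangle^{-9}$.

**(a)** Equation (2) has a unique nonnegative solution $G\in C([0,\infty);L^1_2)$ with $[G]_5$ locally bounded. Let $f^\varepsilon$ be any renormalized solutions of (1) with $\|f^\varepsilon(t)\|_{L^1_2}\le\|f_0\|_{L^1_2}$. Then, for every $T$,
$$\sup_{0\le\tau\le T}\Big\|\int f^\varepsilon(e^{\tau/\varepsilon},x,\cdot)\,dx-G(\tau)\Big\|_{L^1_2}\longrightarrow0\qquad(\varepsilon\to0).$$

**(b)** If the $f^\varepsilon$ are even solutions in the sense of §1.3, the convergence is uniform on $0\le\tau<\infty$ against each $\Phi\in C^2(\mathbb R^3)$ with bounded Hessian. Moreover, $G(\tau)$ converges weakly to a measure $G_\infty$ on the axis, and $\mu^\varepsilon_\infty\rightharpoonup G_\infty$.

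### 1.5 Method

Cristian and Velázquez [7] study coagulating particles that fall at a size-dependent speed. In self-similar variables and logarithmic time, transport contracts their solution onto the curve "position equals speed", while the quadratic term keeps its full strength. Formally, only particles of equal speed then interact. They control the concentration by barriers built from mollified Dirac masses.

For (1), their change of variables is $s=\log t$, $y=x/t$, $F(s,y,v)=tf(t,ty,v)$. It gives

$$\partial_sF+\partial_y(\xi F)=\varepsilon Q(F,F),\qquad \xi=u-y. \tag{3}$$

Particles on the diagonal $\{y=u\}$ still have different transverse velocities, so they keep colliding. Each collision turns transverse energy into longitudinal energy, which the contraction then turns into bulk motion. Theorem 3 makes this rigorous with barriers of the type used in [7].

For large data we must also control collisions off the diagonal. We do so with a monotonicity formula in the spirit of the interaction potentials of Glimm [9], Tartar and Bony. It uses neither entropy nor smallness.

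## 2. A monotonicity formula

Call $F$ *regular* if it comes from a strong solution, in which case we set $\kappa=1$, or from some $f_j$, in which case $\kappa=\kappa_j$. Unmarked integrals are over all phase-space variables present. Put

$$\mathcal C\Phi=\int b\,\big(\Phi(v')+\Phi(v_*')-\Phi(v)-\Phi(v_*)\big)\,d\sigma .$$

Collisions contribute $\frac\varepsilon2\int\kappa|z|^\gamma\,\mathcal C\Phi\,FF_*$ to the derivative of $\int\Phi F$. Taylor's formula at $V$ gives

$$|\mathcal C\Phi|\le\tfrac12|z|^2\sup_{B(V,|z|/2)}|D^2\Phi| . \tag{4}$$

The probability measures $b(e\cdot\sigma)d\sigma$, $e\in S^2$, are uniformly absolutely continuous. Hence

$$\beta:=\inf_{e\in S^2}\int b(e\cdot\sigma)|\sigma_1|\,d\sigma>0 .$$

Set $\lambda=2/\beta$.

In this section, $\phi:\mathbb R\to[0,\infty)$ is convex and nondecreasing, with $\phi''\in L^\infty$. If $\gamma<1$, we also require $\phi''\le\phi'$. Define

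$$g_\phi(p,h)=\phi(p+h)+\phi(p-h)-2\phi(p)=\int_{-|h|}^{|h|}(|h|-|a|)\,\phi''(p+a)\,da .$$

**Lemma 4.** Regard $\phi$ as a function of the first velocity component. Then

$$|z|^\gamma\,\mathcal C\phi+\lambda z_1\big(\phi(u)-\phi(u_*)\big)\ \ge\ \tfrac12|z|^\gamma g_\phi(V_1,\beta|z|/2).$$

*Proof.* The function $g=g_\phi(V_1,\cdot)$ is even and convex, with $g(0)=0$. By Jensen's inequality,

$$\mathcal C\phi=\int b\,g(|z||\sigma_1|/2)\,d\sigma-g(z_1/2)\ge g(\beta|z|/2)-g(z_1/2).$$

Let $d=|\phi(u)-\phi(u_*)|$, so that $z_1(\phi(u)-\phi(u_*))=|z_1|d\ge0$.

If $|z_1|\le\beta|z|/2$, convexity gives $g(z_1/2)\le\frac12g(\beta|z|/2)$, and the claim follows.

Otherwise $|z|\le\lambda|z_1|$. Since $\phi$ is nondecreasing, $g(z_1/2)\le d$. If $\phi''\le\phi'$, the integral formula also gives $g(z_1/2)\le|z_1|d$. So for every $\gamma$ we have $g(z_1/2)\le|z_1|^{1-\gamma}d$. Therefore $|z|^\gamma g(z_1/2)\le\lambda|z_1|d$, which proves the claim. ∎

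Let $n=\int F\,dv$, and let $r(s,y)=\int_{-\infty}^yn\,dy'\in[0,m]$ be the mass to the left of $y$.

**Proposition 5.** Let $F$ be regular, let $\vartheta\in\{0,1\}$, and put $J(s)=\int e^{\lambda r}\phi(u-\vartheta y)F$. Then

$$J'+\vartheta\int e^{\lambda r}\xi\,\phi'(\xi)F\ \ge\ \frac\varepsilon4\int\kappa|z|^\gamma g_\phi(V_1-\vartheta y,\beta|z|/2)\,FF_* . \tag{5}$$

In particular, $\int e^{\lambda r}\phi(u)F$ is nondecreasing.

*Proof.* Conservation of mass gives $\partial_sr=-\int\xi F\,dv$. Hence $(\partial_s+\xi\partial_y)r=\int z_1F_*\,dv_*$. Differentiate $J$ and symmetrize in $v,v_*$. The left side of (5) equals

$$\frac12\int e^{\lambda r}\Big[\lambda z_1(\phi-\phi_*)+\varepsilon\kappa|z|^\gamma\,\mathcal C\phi\Big]FF_* ,$$

with $\phi$ translated by $\vartheta y$. The first term in the bracket is nonnegative, so multiplying it by $\varepsilon\kappa\le1$ decreases the integral. Now apply Lemma 4 and $e^{\lambda r}\ge1$.

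To justify the differentiation, use the original variables on an interval $[1,T]$. The function $r$ is continuous and belongs to $W^{1,1}_{\rm loc}$. So it is absolutely continuous along almost every characteristic, and the product rule holds there. It remains to check that $\Omega|z_1|ff_*$ is integrable.

Integrating the gain term along characteristics gives $f(t,x+(t-1)u,v)\le\bar f(x,v)$ on $[1,T]$, for some $\bar f\in L^1(\Omega\,dx\,dv)$. Consequently

$$\int_1^T\!\!\int|z_1|f(t,x+(t-1)u,v_*)\,dv_*\,dt\le\int_1^T\!\!\int|z_1|\bar f(x+(t-1)z_1,v_*)\,dv_*\,dt\le\|\bar f\|_{L^1}.$$

Multiplying by $\Omega\bar f(x,v)$ and integrating proves the integrability. ∎

The reflection $(y,u)\mapsto(-y,-u)$ preserves regular solutions. We will always add (5) to its reflected version. On the right side, this replaces $\phi''(a)$ by $\phi''(a)+\phi''(-a)$.

We also need the fact that a slowly varying multiple of the energy is almost a collision invariant.

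**Lemma 6.** Let $\Phi(v)=\langle v\rangle^2a(\log\langle v\rangle)$ with $a\in C^2$. Put $R=|V|+|z|$ and $A=\sup_{[0,\log\langle R\rangle]}(|a'|+|a''|)$. Then $|\mathcal C\Phi|\le CA|z|^2$, with an absolute constant $C$.

*Proof.* We have $\mathcal C\Phi=\mathcal C\Psi$, where $\Psi=\Phi-a(\log\langle R\rangle)\langle v\rangle^2$. For $|v|\le R$,

$$|\Psi|\le A\langle v\rangle^2\log\frac{\langle R\rangle}{\langle v\rangle}\le A\langle R\rangle^2,\qquad |D^2\Psi|\le CA\Big(1+\log\frac{\langle R\rangle}{\langle v\rangle}\Big).$$

If $|z|\ge\langle R\rangle/4$, use the first bound. Otherwise $\langle v\rangle\ge\langle R\rangle-\frac32|z|\ge\langle R\rangle/2$ on $B(V,|z|/2)$, and the second bound together with (4) applies. ∎

## 3. Proof of Theorem 1

Define

$$P=\int\xi^2F,\qquad W=\int|w|^2F,\qquad \mathcal E=P+W,\qquad D=\int|z|^{2+\gamma}FF_* .$$

Since the mean velocity minimizes the local quadratic deviation, $\Theta\le\mathcal E$. Constants may now depend on $f_0$ and the kernel, but not on $\varepsilon$ or $j$.

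**Proposition 7.** Every solution has the following properties. Here $\Phi\in C^2(\mathbb R^3)$ has bounded Hessian.

1. $\displaystyle\lim_{R\to\infty}\sup_s\int_{|y|+|v|>R}(1+y^2+|v|^2)F=0$.
2. $\mathcal E'=-2P$ and $\varepsilon\int_0^\infty D\,ds\le C$. The functions $P$ and $\int\Phi F$ have bounded variation on $[0,\infty)$.
3. If $\gamma=1$, then for $s'\ge s$,
$$\varepsilon\int_s^\infty D\le C\mathcal E(s),\qquad\Big|\int\Phi F(s')-\int\Phi F(s)\Big|\le C\|D^2\Phi\|_\infty\,\mathcal E(s).$$

*Proof.* We first treat regular $F$, with $D$ replaced by $D_\kappa=\int\kappa|z|^{2+\gamma}FF_*$. Regular solutions conserve mass, momentum and energy.

*Property 2.* For fixed $y$, the function $\xi^2+|w|^2$ is a collision invariant. So (3) gives $\mathcal E'=-2P$, and

$$\int_s^\infty P\le\tfrac12\mathcal E(s). \tag{6}$$

Use (5) with $\vartheta=0$ and $\phi(u)=\int_{-\infty}^u\log(1+e^a)\,da$. This function satisfies

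$$\phi''\le\phi',\qquad \phi\le C\langle u\rangle^2,\qquad \phi''(a)+\phi''(-a)=1 .$$

Adding the reflected inequality and integrating in time gives

$$\varepsilon\int_0^\infty D_\kappa\,ds\le C\beta^{-2}e^{\lambda m}\int\langle v\rangle^2f_0 . \tag{7}$$

By (4),

$$|P'+2P|\le\varepsilon D_\kappa,\qquad\Big|\frac d{ds}\int\Phi F\Big|\le\varepsilon\|D^2\Phi\|_\infty D_\kappa . \tag{8}$$

Together with (6) and (7), this bounds the variations.

*Property 3.* Use (5) with $\vartheta=1$ and $\phi(a)=a_+^2/2$, and add the reflected inequality. By (6),

$$\varepsilon\int_s^{s'}D_\kappa\le C\Big(P(s')+\int_s^{s'}P\Big)\le C\mathcal E(s).$$

The second estimate follows from (8).

*Property 1.* Let $0\le\chi\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Apply Lemma 6 with $a(\ell)=\chi(\ell/L)$, $L\ge1$. By (7),

$$\int_{\langle v\rangle\ge e^{2L}}\langle v\rangle^2F(s)\le\int_{\langle v\rangle\ge e^L}\langle v\rangle^2f_0+\frac CL .$$

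If $h\ge0$ is convex with $h''$ bounded, then

$$\frac d{ds}\int h(y)F=\int h'(y)(u-y)F\le\int\big(h(u)-h(y)\big)F .$$

Hence

$$\sup_s\int h(y)F\le\max\Big(\int h(x)f_0,\ \sup_s\int h(u)F\Big). \tag{9}$$

Taking $h=(|y|-R)_+^2$ proves property 1, uniformly over regular solutions with datum $f_0$.

*Passage to the limit.* By this uniformity, the moments of $F_j(s)$ of order at most two converge for every $s$. So the conservation laws, the integrated identity for $\mathcal E$, and all the estimates not involving $D$ pass to the limit.

For $D$, use the strong convergence of velocity averages. Along a further subsequence, for almost every $(t,x)$, we have $\rho_j\to\rho<\infty$ and $f_j(t,x,\cdot)\to f(t,x,\cdot)$ vaguely. At such points $\kappa_j\to1$ locally uniformly in $z$. Lower semicontinuity and Fatou's lemma give $\int_ID\le\liminf_j\int_ID_{\kappa_j}$ for each interval $I$. ∎

Part (a) of Theorem 1 is now proved, because $FF_*\,dy\,ds=ff_*\,dx\,dt$.

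*Proof of (b).* The function $P$ is integrable and has bounded variation, so $P(s)\to0$. For $\Phi\in C^2_c$, the integral $\int\Phi F(s)$ has a limit. By tightness, the velocity marginal converges to a measure $\mu_\infty$. Every weak limit point of $F(s)$ has this marginal and is carried by $\{y=u\}$, so the limit point is unique. Property 1 extends the convergence to test functions of quadratic growth.

*Proof of (c).* Define $\theta(s,y)\ge0$ by $n\theta^2=\int|v-U|^2F\,dv$. Then $\iint|z|^2FF_*\,dv\,dv_*=2n^2\theta^2$, and Jensen's inequality gives

$$D\ge\int n^2\theta^{2+\gamma}\,dy,\qquad\text{while}\qquad\Theta=\int n\theta^2\,dy . \tag{10}$$

Fix $\delta>0$, and choose $R$ so that the tail in property 1 is at most $\delta/4$. For $\eta>0$, split the integral for $\Theta$ into three parts.

* Since $n\theta^2\le\int|v|^2F\,dv$, the set $\{n\le\eta\}$ contributes at most $\delta/4+2R^3\eta$.
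* The set $\{\theta\le\eta\}$ contributes at most $m\eta^2$.
* The rest contributes at most $\eta^{-1-\gamma}D$.

For small $\eta$ we obtain $\Theta\le\delta/2+\eta^{-1-\gamma}D$. So $\{s:\Theta>\delta\}$ has finite measure.

Choose $s_i$ such that $\{s\ge s_i:\Theta>1/i\}$ has measure at most $2^{-i}$. Let $\mathcal N$ be the image of the union of these sets under $s\mapsto e^s$.

*Proof of (d).* It suffices to show that $\int\min(f(t),S_t|h|)\to0$ outside $\mathcal N$. By approximation in $L^1$, we may assume $|h|\le M\mathbf 1_{|x|,|u|\le M}$. Split according to whether $|w-U_\perp(t,x)|$ exceeds $\eta$. This gives

$$\int\min(f(t),S_t|h|)\le\eta^{-2}\Theta(t)+4\pi M^3\eta^2 .$$

Use (c), and then let $\eta\to0$.

*Proof of (e).* Here $W\le\Theta\le P+W$. By (b), $W\to\int|w|^2d\mu_\infty$, and by (c) this limit is zero. Finally, $P\to0$. ∎

## 4. Proof of Theorem 2

### 4.1 Moments

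Let $F$ be regular and even, and put $\delta=k-2\in(0,1)$. For $N\ge1$ define

$$a(\ell)=\exp\big(\delta N\tanh(\ell/N)\big),\qquad\omega(R)=a(\log\langle R\rangle),\qquad\Phi=\langle v\rangle^2\omega(|v|).$$

Then $|a'|+|a''|\le4\delta a$. The weight $\omega$ is bounded and nondecreasing, satisfies $\omega(2R)\le2\omega(R)$, and increases to $\langle R\rangle^\delta$ as $N\to\infty$. In particular, $M=\sup_s\int\Phi F$ is finite. Set

$$X=\varepsilon\int_0^\infty\!\!\int\kappa|z|^3\omega(|V|+|z|)FF_*,\qquad X_1=\varepsilon\int_0^\infty\!\!\int\kappa|z|^3\omega(|V_1|+|z|)FF_* .$$

In the next three estimates the constants are absolute.

First, Lemma 6 gives $M\le\int\Phi f_0+C\delta X$.

Second, use (5) with $\vartheta=0$, where $\phi=0$ on $(-\infty,0]$ and $\phi''=\omega$ on $(0,\infty)$. We have $\phi(u)\le\Phi(v)$. Also, for $h>0$,

$$\int_{-h}^h(h-|\zeta|)\,\omega(|V_1+\zeta|)\,d\zeta\ge c\,h^2\omega(|V_1|+h),$$

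as one sees by keeping only those $\zeta$ with $h/4\le|\zeta|\le h/2$ and $\zeta V_1\ge0$. Adding the reflected inequality therefore gives $X_1\le Ce^{\lambda m}M$.

Third, $X\le3X_1$. Indeed, the region $|V_\perp|\le|V_1|+|z|$ contributes at most $2X_1$. On its complement, substitute $w_*\mapsto-w_*$. This preserves $FF_*$ and $V_1$, and replaces $z$ by $\tilde z=(z_1,2V_\perp)$, where $|\tilde z|\ge|V|+|z|$. Since $\kappa|z|^3$ is nondecreasing in $|z|$, the complement contributes at most $X_1$.

Altogether, $M\le\int\Phi f_0+C\delta e^{\lambda\bar m}M$. Choose $k_0$ so that $C(k_0-2)e^{\lambda\bar m}\le\frac12$, and let $N\to\infty$. Then apply (9) to convex functions increasing to $|y|^k$. We obtain

$$\sup_s\int(|y|^k+|v|^k)F\le C. \tag{11}$$

This bound passes to weak limits.

### 4.2 The upper bound

Now define $\theta$ by $n\theta^2=\int|w|^2F\,dv$. By evenness, the argument for (10) gives $D\ge\int n^2\theta^3dy$. By (11) and Jensen's inequality, $\int n(|y|^k+\theta^k)\,dy\le C$.

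For $R>0$, split $W=\int n\theta^2dy$ into three parts.

* The set $\{\max(|y|,\theta)>R\}$ contributes at most $CR^{2-k}$.
* The set $\{n\theta\ge R^{-k}\}$ contributes at most $R^kD$.
* The rest has length at most $2R$, and on it $n\theta^2\le R^{1-k}$.

Thus $W\le CR^{2-k}+R^kD$. Choosing $R$ so that the first term equals $W/2$ gives

$$D\ge cW^p,\qquad p=1+\frac k{k-2}.$$

Since $P$ is bounded, $\mathcal E^p\le C(P+D)$. By (6) and Proposition 7(3),

$$Y(s):=\varepsilon\int_s^\infty\mathcal E^p\le C\mathcal E(s).$$

Hence $Y'\le-c\varepsilon Y^p$, and so $Y(s)\le C(\varepsilon s)^{-1/(p-1)}$. As $\mathcal E$ is nonincreasing, $\varepsilon s\,\mathcal E(2s)^p\le Y(s)$. Since $1/(p-1)=1-2/k$, we conclude that

$$\mathcal E(s)\le C(1+\varepsilon s)^{-(1-2/k)} . \tag{12}$$

This proves (a).

### 4.3 The lower bounds

We count particles that have not yet collided. The characteristic starting at $(x,v)$ is $y(s)=e^{-s}x+(1-e^{-s})u$. Put

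$$\mathcal A(x,v)=\int_1^t\nu_f(t',x+(t'-1)u,v)\,dt'=\int_0^s\nu_F(s',y(s'),v)\,ds' .$$

The mild formulation gives $f(t,x+(t-1)u,v)\ge f_0e^{-\mathcal A}$. For a set $Z=I\times I'\times L$ in the variables $(x,u,w)$, Jensen's inequality yields

$$\Theta\ge W\ge|Z|\,\inf_Z\big(|w|^2f_0\big)\,e^{-\bar{\mathcal A}},$$

where $\bar{\mathcal A}$ is the average of $\mathcal A$ over $Z$.

*Proof of (b).* Fix $k'\in(2,k)$. Then (11) and (12) hold with exponent $k'$, which gives the upper bound. For $R\ge2$, take

$$I=[-1,1],\qquad I'=[R,2R],\qquad L=\{R\le|w|\le2R\}.$$

On $Z$ we have $|z|\le3R+|v_*|$.

For $t'\le2$, the bounds on $\int(x^2+|v|^2)f$ give

$$\int_I\nu_f(t',x+(t'-1)u,v)\,dx\le C+CR\,\langle(t'-1)R\rangle^{-2}.$$

So these times contribute at most $C$ to $\bar{\mathcal A}$.

For $t'\ge2$ we have $y(s')\ge R/4$. If $(x,u)$ is uniform on $I\times I'$, then $y(s')$ has density at most $2/R$. By (11),

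$$\int_{y\ge R/4}(3R+|v|)F\le CR^{1-k'} .$$

Hence $\bar{\mathcal A}\le C+CsR^{-k'}$. Taking $R=s^{1/k'}$ gives $\Theta\ge cR^{2-k}=cs^{-(k-2)/k'}$ for large $s$. Since $k'<k$ is arbitrary, (b) follows.

*Proof of (c).* Take fixed small intervals $I\ni x_0$ and $I'\ni u_0$. For large $s$, let $L=\{\frac1{2s}\le|w|\le\frac1s\}$. The density of $y(s')$ is now bounded uniformly in $s'$. Along these characteristics,

$$|z|\le Ce^{-s'}+s^{-1}+|(\xi_*,w_*)| .$$

By Cauchy–Schwarz, $\bar{\mathcal A}\le C+C\int_0^s\mathcal E^{1/2}$. Therefore

$$W(s)\ge cs^{-4}\exp\Big(-C\int_0^s\mathcal E^{1/2}\Big).$$

Since $\mathcal E\to0$, this gives $\Theta\ge e^{-o(s)}=t^{-o(1)}$.

Suppose that $W=o(s^{-4})$. The identity $\mathcal E'=-2\mathcal E+2W$ then gives $\mathcal E=O(s^{-4})$, so $\mathcal E^{1/2}$ is integrable. The last display now gives $W\ge cs^{-4}$, a contradiction. ∎

## 5. Proof of Theorem 3

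### Step 1. Collisions between layers

By Archimedes' theorem, $\sigma_1$ is uniform on $[-1,1]$. So $u'$ is uniform on an interval of length $|z|$, and the Jacobian cancels the hard-sphere rate. This cancellation is also used in [3].

For functions $K,L$ on $\mathbb R^3$, it gives

$$Q^+(K|_a,L|_{a'})(u,w)=\int_{|z|>2|u-V_1|}\int_{S^1}K\big(a,w-\varrho e+\tfrac{z_\perp}2\big)\,L\big(a',w-\varrho e-\tfrac{z_\perp}2\big)\,de\,dz_\perp . \tag{13}$$

Here $z=(a-a',z_\perp)$, $V_1=(a+a')/2$, $\varrho^2=|z|^2/4-(u-V_1)^2$, and $de$ is the uniform probability measure on $S^1$.

Since $\langle v'\rangle\le\langle v\rangle+\langle v_*\rangle$, we obtain for $G\ge0$

$$\int\langle v'\rangle^iq_G(a,u',w')\,dw'\le\iint(\langle v\rangle+\langle v_*\rangle)^i\,\mathbf 1_{|u'-a|\le|z|/2}\,G(v)G(v_*)\,dw\,dw_* , \tag{14}$$

where $v=(a,w)$ and $v_*=(a,w_*)$.

Let $|K|_\star$ be the $L^2(du)$ norm of $\int\langle v\rangle^3|K|\,dw$. Then $|K|_\star\le[K]_3+\|K\|_{L^1_3}$. Define

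$$\Gamma_{d,d'}(K,L)(y,v)=Q^+(K|_{y-d},L|_{y-d'})(v),$$

$$\mathcal R_d(K,L)=\int\langle v\rangle^2|K(v)|\,\Big|\,|(d,w-w_*)|\,L(u+d,w_*)-|w-w_*|\,L(u,w_*)\Big|\,dw_*\,dv .$$

**Lemma 8.** Both $\|\Gamma_{d,d'}(K,L)\|_{L^1_2(dy\,dv)}$ and $\mathcal R_d(K,L)$ are at most $C|K|_\star|L|_\star$. If this product is finite, then $\Gamma_{d,d'}\to\Gamma_{0,0}$ in $L^1_2$ and $\mathcal R_d\to0$ as $d,d'\to0$.

*Proof.* The bounds follow from $|z|(\langle v\rangle^2+\langle v_*\rangle^2)\le2\langle v\rangle^3\langle v_*\rangle^3$ and Cauchy–Schwarz. By these bounds and density, it suffices to prove the limits for $K,L\in C_c(\mathbb R^3)$.

For such functions the limit of $\mathcal R_d$ is immediate. By (13), the functions $\Gamma_{d,d'}$ with $|d|,|d'|\le1$ are uniformly bounded, have a common compact support, and converge pointwise. Dominated convergence finishes the proof. ∎

### Step 2. The truncated diagonal equation

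Replace the rate $|z|$ in (2) by $\min(|z|,N)$, and denote the resulting terms by $q^N$ and $\nu^N$. By (14), the right side of the equation is a bounded quadratic map on the space with norm $\|G\|_{L^1_5}+[G]_5$. So there is a local solution $G^N$. It is nonnegative, by the usual iteration with the loss term in an integrating factor, and it conserves mass and energy.

Integrating (14) in $a$ gives

$$\Big[\int q^N\,da\Big]_5\le Cm\,[G^N]_5,\qquad\Big\|\int q^N\,da\Big\|_{L^1_5}\le CNm\,[G^N]_5 .$$

These bounds are linear in $[G^N]_5$. Hence $G^N$ is global, and

$$[G^N(\tau)]_5\le C_T\qquad(\tau\le T). \tag{15}$$

Here and below, $C_T$ is independent of $N$ and $\varepsilon$. Since $(|z|-N)_+\le|z|^2/N$, we also have

$$\|q_{G^N}-q^N\|_{L^1_2(da\,dv)}+\|(\nu^{\rm d}_{G^N}-\nu^N)G^N\|_{L^1_2}\le\frac{Cm\,[G^N]_4}N\le\frac{C_T}N . \tag{16}$$

### Step 3. An approximate solution made of thin layers

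With $\tau=\varepsilon s$, let $H$ solve the linear problem

$$\partial_sH+\partial_y(\xi H)=\varepsilon\big(q^N(\tau,y,v)-\nu^N(\tau,v)H\big),\qquad H(0)=f_0 .$$

Integration in $y$ shows that $\int H\,dy=G^N(\tau)$. In particular, $H$ conserves mass and energy.

Fix $\tau\in(0,T]$. We use the parameter $\alpha=(\tau',\zeta)\in[0,\tau]\times\mathbb R$, with the measure $d\alpha=(\delta_0+d\tau')\otimes d\zeta$. Define

$$K^\alpha(v)=\exp\Big(-\int_{\tau'}^\tau\nu^N(\cdot,v)\Big)\times\begin{cases}f_0(u+\zeta,v),&\tau'=0,\\ q^N(\tau',u+\zeta,v),&\tau'>0,\end{cases}$$

and $d_\alpha=\zeta e^{-(\tau-\tau')/\varepsilon}$. The functions $K^\alpha$ do not depend on $\varepsilon$. For almost every $\alpha$, $d_\alpha\to0$ as $\varepsilon\to0$.

The transport semigroup of (3) maps $h$ to $e^sh(u+e^s(y-u),v)$. Write Duhamel's formula, and substitute $\zeta=e^{(\tau-\tau')/\varepsilon}(y-u)$. As measures in $v$, we get

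$$H(s,y,\cdot)=\int K^\alpha|_{y-d_\alpha}\,d\alpha,\qquad G^N(\tau)=\int K^\alpha\,d\alpha . \tag{17}$$

Next,

$$[K^\alpha]_3\le C_T\langle\zeta\rangle^{-2}.$$

For $\tau'=0$ this follows from the assumption on $f_0$. For $\tau'>0$ it follows from (14) and (15), because $\mathbf 1_{|\zeta|\le|z|/2}\le\langle\zeta\rangle^{-2}(\langle v\rangle+\langle v_*\rangle)^2$.

This is the mollified-Dirac barrier. However thin the layers become, it gives

$$\operatorname*{ess\,sup}_y\int\langle v\rangle^3H\,dv\le\int[K^\alpha]_3\,d\alpha\le C_T . \tag{18}$$

Since $\int\|K^\alpha\|_{L^1_3}d\alpha=\|G^N(\tau)\|_{L^1_3}$, we also have $\int|K^\alpha|_\star\,d\alpha<\infty$.

### Step 4. Consistency

Let $E=Q(H,H)-(q^N-\nu^NH)$. By (17),

$$Q^+(H,H)-q_{G^N}=\iint\big(\Gamma_{d_\alpha,d_{\alpha'}}-\Gamma_{0,0}\big)(K^\alpha,K^{\alpha'})\,d\alpha\,d\alpha',$$

$$\|(\nu_H-\nu^{\rm d}_{G^N})H\|_{L^1_2}\le\iint\mathcal R_{d_\alpha-d_{\alpha'}}(K^\alpha,K^{\alpha'})\,d\alpha\,d\alpha' .$$

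By Lemma 8 and dominated convergence, as $\varepsilon\to0$ the first expression tends to zero in $L^1_2$, and the second tends to zero. With (16), this gives $\limsup_{\varepsilon\to0}\|E\|_{L^1_2}\le C_T/N$ for each $\tau\in(0,T]$.

By (15) and (18), $\|E\|_{L^1_2}\le C_T$ for all $\tau\le T$. Therefore

$$\limsup_{\varepsilon\to0}\int_0^T\|E\|_{L^1_2}\,d\tau\le\frac{C_T}N . \tag{19}$$

### Step 5. Stability

We use a weak–strong argument of the type found in Lions [12] and Mischler–Wennberg [13]. Let $F$ be the rescaling of $f^\varepsilon$, and put $h=(H-F)_+$. Since $F\ge H-h\ge0$,

$$Q^+(H,H)-Q^+(F,F)\le2Q^+(h,H).$$

On $\{H>F\}$ we also have

$$F\nu_F-H\nu_H\le H\nu_{|F-H|}-h\nu_H .$$

So, along almost every characteristic,

$$\partial_sh+\partial_y(\xi h)\le\varepsilon\big(2Q^+(h,H)-h\nu_H+H\nu_{|F-H|}+|E|\big).$$

Each term on the right is in $L^1_2$, by (18) and $h\le H$. Conservation of energy in collisions gives

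$$\int\langle v\rangle^2\big(2Q^+(h,H)-h\nu_H\big)=\int|z|\langle v_*\rangle^2hH_* .$$

Using $|z|\le\langle v\rangle\langle v_*\rangle$ and (18), we obtain

$$\|h(s)\|_{L^1_2}\le\varepsilon\int_0^s\big(C_T\|F-H\|_{L^1_2}+\|E\|_{L^1_2}\big)\,ds' .$$

The assumed bound on $\|f^\varepsilon(t)\|_{L^1_2}$ gives

$$\|F-H\|_{L^1_2}=2\|h\|_{L^1_2}+\int\langle v\rangle^2(F-H)\le2\|h\|_{L^1_2}.$$

Gronwall's lemma and (19) now yield

$$\limsup_{\varepsilon\to0}\ \sup_{s\le T/\varepsilon}\|F(s)-H(s)\|_{L^1_2}\le\frac{C_T}N . \tag{20}$$

### Step 6. Conclusion

Recall that $\int H\,dy=G^N$, and that solutions $f^\varepsilon$ exist by §1.3. So (20) shows that $(G^N)$ is a Cauchy sequence in $C([0,T];L^1_2)$, and that $\int F(\tau/\varepsilon)\,dy$ converges in this space to its limit $G$.

By (15) and Fatou's lemma, $[G]_5\le C_T$. On sets where $[\,\cdot\,]_1$ is bounded, the right side of (2) is Lipschitz from $L^1_1$ to $L^1$. Together with (16), this shows that $G$ solves (2).

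Now let $\tilde G$ be any solution in the stated class. Its gain and loss terms are bounded in $L^1_3$ by $C\|\tilde G\|_{L^1}[\tilde G]_4$. So $\tilde G$ stays in $L^1_3$ and conserves mass and energy. Steps 3–5 apply to $\tilde G$ with $N=\infty$, and show that the same marginals converge to $\tilde G$. Hence $\tilde G=G$. This proves (a).

For (b), Proposition 7(3) and (12) give some $\delta>0$ such that, for $\tau'\ge\tau$ and uniformly in $\varepsilon$,

$$\Big|\int\Phi F(\tau'/\varepsilon)-\int\Phi F(\tau/\varepsilon)\Big|+W(\tau/\varepsilon)\le C_\Phi(1+\tau)^{-\delta}.$$

By (a), $G$ satisfies the same bound. Its energy is constant, so it converges weakly to a measure $G_\infty$ carried by $\{w=0\}$. Finally, use (a) on $[0,T]$ and the last bound on $[T,\infty)$, and let $T\to\infty$. This gives the uniform convergence, and hence $\mu_\infty^\varepsilon\rightharpoonup G_\infty$. ∎

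## 6. Scope

Theorems 1 and 2 cover strong solutions and all limits of the approximation in §1.3. They are not claimed for renormalized solutions that arise in neither way. I do not know whether the exceptional set in Theorem 1(c) can be removed when there is a transverse drift. For rapidly decaying data, Theorem 2 gives a logarithmic upper bound and, under the positivity assumption in (c), excludes any power of $t$. It does not identify the exact power of $\log t$ for such data.
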